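\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\title[Two-ends Furstenberg inequality and decay of $L^p$-means]{Two-ends Furstenberg inequality and Wolff's problem on the decay of $L^p$-means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ex}[equation]{Example}
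\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Wolff asked how fast the $L^p$-means of the Fourier transform of an $\alpha$-dimensional planar measure decay when $1\le p<2$. We find the sharp exponent on the parabola for all $p$ and $\alpha$, and on the circle for $p\geq\max\{3/2,3/(1+\alpha)\}$. The proof combines the two-ends Furstenberg inequality with a selection of intermediate scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Fourier transform of a fractal measure need not decay at infinity, but it does decay on average over the dilates of a curved arc.

\begin{definition}[Decay exponent]
Let $\Sigma\subset\R^2$ be a compact smooth curve with nowhere vanishing curvature. A Borel measure $\mu$ on the unit disc is \emph{$\alpha$-Frostman} if $\mu(B(z,r))\le r^\alpha$ for all $z$ and $r>0$. We denote by $\sigma_p(\alpha,\Sigma)$ the supremum of those $\sigma$ for which
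\[
\|\hat\mu(R\,\cdot)\|_{L^p(\Sigma)}\lesssim R^{-\sigma}
\]
holds uniformly over $R\ge1$ and all $\alpha$-Frostman measures $\mu$.
\end{definition}

Wolff \cite{Wolff} computed this exponent for the circle when $p\ge2$. He left open the range $1\le p<2$, and related it to Furstenberg sets. If $\alpha\le1/2$, the answer in this range is $\alpha/2$: the bound of Mattila \cite{Mat} is matched by attaching random signs to $R^\alpha$ separated points. We therefore assume $1/2<\alpha<2$ throughout. One obstruction to decay is present on every curve.

\begin{ex}\label{ex-knapp}
A single wave packet when $\alpha\le1$, and a fan of $R^{(\alpha-1)/2}$ wave packets when $\alpha\ge1$, show that $\sigma_p(\alpha,\Sigma)\le k_p(\alpha)$, where
\[
k_p(\alpha):=\begin{cases}\frac1{2p},&\alpha\le1,\\[2pt] \frac{\alpha-1}{2}+\frac{2-\alpha}{2p},&\alpha\ge1.\end{cases}
\]
The details are in Subsection \ref{sub-examples}.
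\end{ex}

Our main theorem says that on the parabola there is exactly one further obstruction, and that no other curve behaves worse.

\begin{thm}\label{thm-main}
Let $1/2<\alpha<2$ and $1\le p\le2$. For every curve $\Sigma$ as above,
\begin{equation}\label{eq-main}
\sigma_p(\alpha,\Sigma)\ge\min\Big\{\frac{\alpha+1}{6},\,k_p(\alpha)\Big\}.
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] if $p\ge p_\alpha:=\max\{\frac32,\frac3{1+\alpha}\}$, equality holds for every $\Sigma$, in particular for the circle;
\item[(ii)] if $\Sigma$ is an arc of a parabola, equality holds for every $p\in[1,2]$.
\end{itemize}
\end{thm}

For $p=2$ the exponent is $\max\{1/4,\alpha/4\}$. This is due to Mattila \cite{Mat} for $\alpha\le1$ and to Wolff \cite{Wolff} for $\alpha\ge1$; see also Sj\"olin \cite{Sj} and Erdo\u{g}an \cite{Erd}. The closest earlier work for $p<2$ is that of Wu \cite{Wu}, who brought the two-ends Furstenberg inequality to this problem. He treated $\alpha=1$ and obtained the sharp value $1/(2p)$ for $9/5\le p\le2$, and hence the lower bound $5/18$ at $p=1$. To our knowledge these were the best bounds available. At $\alpha=1$, Theorem \ref{thm-main} gives the sharp value for $3/2\le p\le 2$, and the bound $1/3$ at $p=1$.

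We do not determine the exponent of the circle when $p<p_\alpha$. The example behind (ii) uses the arithmetic of the parabola, and the circle may well have better decay. What (ii) does show is that curvature alone cannot give more than \eqref{eq-main}.

\subsection{Outline of the proof and plan of the paper}
By duality, we have to estimate a Fourier extension $Ef$ against a fractal weight. We decompose $Ef$ into wave packets at many scales. After pigeonholing, the directions of the packets through a point form a uniform tree.

The main idea comes from the scale selection lemma in the proof of the two-ends Furstenberg inequality by O'Regan, Wu and Yi \cite{OWY}; see also Demeter and Wang \cite{DW}. A uniform family can be cut at a scale above which it is a Katz--Tao set and below which it is a Frostman set, and the two parts can then be treated by different estimates. We cut the tree of directions twice. Put $\kappa=(2\alpha-1)/3$.
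\begin{enumerate}
\item The first cut uses the exponent $(2-\alpha)/3$. Above it, there are so few directions that we can afford the triangle inequality, because the two-ends Furstenberg inequality shows that the relevant tubes carry little weight.
\item Below the first cut, $L^2$-orthogonality reduces matters to a smaller ball unless the weight is spread along each tube. The Furstenberg set estimate, applied once to the tubes and once to the points, improves this spreading to dimension $\kappa$.
\item The second cut uses the exponent $1-\kappa$. Below it we apply refined decoupling. Above it we average two bounds: the triangle inequality, and the estimate being proved, at a smaller scale.
\end{enumerate}
Section \ref{sec2} collects the tools, and Section \ref{sec3} carries out these three steps. Section \ref{sec4} deduces Theorem \ref{thm-main} and gives the examples.

\subsection{A weighted extension estimate}
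Fix a smooth $\phi$ on $[-2,2]$ with $\phi''\ne0$ everywhere, write $e(s)=e^{2\pi is}$, and let
\[
Ef(x,t):=\int_{-1}^1e(x\xi+t\phi(\xi))f(\xi)\,d\xi .
\]
The following exponents are used in the whole paper:
\begin{equation}\label{eq-exponents}
\kappa=\frac{2\alpha-1}3,\quad \tau=\min\Big\{\kappa,\frac13\Big\},\quad q=\frac2{1-\tau},\quad \lambda=\kappa-\tau\alpha,\quad m_0=\frac{2-\alpha}3 .
\end{equation}
Thus $q=\min\{3,3/(2-\alpha)\}$ is the conjugate exponent of $p_\alpha$, and $\lambda\ge0$.

\begin{thm}\label{thm-weighted}
Let $\nu$ be a measure on $B_R$ with $\nu(B(z,r))\le r^\alpha$ for all $z$ and all $r\ge1$. Then for every $\epsilon>0$,
\[
\|Ef\|_{L^q(\nu)}\lesssim_\epsilon R^{\lambda/2+\epsilon}\|f\|_q .
\]
\end{thm}

When $\alpha=1$ we have $q=3$ and $\lambda=0$. Taking for $\nu$ a constant multiple of the lift of $dx$ to the graph of a measurable function $t(x)$, we get a maximal estimate.

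\begin{cor}
For every $\epsilon>0$, $\big\|\sup_{|t|\le R}|Ef(\cdot,t)|\big\|_{L^3([-R,R])}\lesssim_\epsilon R^\epsilon\|f\|_3$.
\end{cor}

The corresponding estimates in \cite{Wu} have $L^{18/5}$ on the left-hand side.

\section{Preliminaries}\label{sec2}

\subsection{Notation and definitions}
Implicit constants may depend on $\alpha$ and $\phi$. We write $B_R$ for the disc of radius $R$ about the origin, $|A|$ for the cardinality of a finite set, $|I|$ for the length of an interval, and $\|\nu\|$ for the total mass of $\nu$. A line $x=a+bt$, with $a,b$ bounded, is identified with the point $(a,b)$.

\begin{definition}[Spacing conditions]
Let $A$ be a set of dyadic $\delta$-squares, of dyadic $\delta$-intervals, or of $\delta$-separated lines. It is a \emph{$(\delta,s,C)$-set} if each ball of radius $r\in[\delta,1]$ contains at most $Cr^s|A|$ of its elements. It is a \emph{$(\delta,s,C)$-KT set} if each such ball contains at most $C(r/\delta)^s$ of its elements.
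\end{definition}

\subsection{Incidence estimates}
Put
\[
G(s,t):=\min\Big\{t,\frac{s+t}2,1\Big\}.
\]
The first input is the Furstenberg set estimate of Ren and Wang \cite[Theorem 4.1]{RW}, which builds on work of Orponen and Shmerkin \cite{OS}.

\begin{thm}\label{thm-RW}
For $s\in(0,1]$, $t\in(0,2]$ and $\epsilon>0$ there is $\epsilon'>0$ such that the following holds for small $\delta$. Let $\cL$ be a non-empty $(\delta,t,\delta^{-\epsilon'})$-set of lines. For each $\ell\in\cL$, let $\cP(\ell)$ be a $(\delta,s,\delta^{-\epsilon'})$-set of at least $M$ squares in $[-1,1]^2$ that meet $\ell$. Then
\[
\Big|\bigcup_{\ell\in\cL}\cP(\ell)\Big|\ge\delta^{\epsilon-G(s,t)}M .
\]
The same holds with the roles of lines and squares exchanged.
\end{thm}

The second input is the two-ends Furstenberg inequality. It was proved for lines by Wang and Wu \cite{WW1,WW2}, and for transversal families in \cite{OWY}. We need it for lines only, and in dual form. The dependence on $C_1$ is recorded in \cite[Section 4]{OWY}.

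\begin{thm}\label{thm-twoends}
Let $t\in(0,2)$, $0<\epsilon_2<\epsilon_1<1$ and $\epsilon>0$. The following holds for small $\delta$. Let $\cP$ be a $(\delta,t,C_1)$-KT set of squares in $[-1,1]^2$, and let $\cL$ be a set of $\delta$-separated lines. Suppose that each $p\in\cP$ meets a family $\cL(p)\subset\cL$ of at least $M$ lines such that
\begin{itemize}
\item $\cL(p)$ is a $(\delta,\min\{t,2-t\},C_2)$-KT set;
\item no ball of radius $\delta^{\epsilon_1}$ contains more than $\delta^{\epsilon_2}|\cL(p)|$ lines of $\cL(p)$.
\end{itemize}
Here $C_1,C_2\ge1$. Then
\[
|\cL|\ge\delta^{\epsilon+t\epsilon_1/2}\,C_1^{-1}C_2^{-1/2}\,\delta^{t/2}M^{3/2}|\cP| .
\]
\end{thm}

We will apply both theorems to configurations in a ball of radius $\delta^{-o(1)}$, in which the lines only pass within $\delta^{1-o(1)}$ of the squares. Rescaling and moving to neighbouring squares or lines shows that this costs a factor $\delta^{o(1)}$.

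\subsection{Wave packets at many scales}
Fix an integer $J$ and a small $\epsilon_0>0$. Let $K$ be a large power of $2$, and put $N=K^J$ and $R=N^2$. We write $A\les B$ if $A\le C_{J,\epsilon_0}R^{C_J\epsilon_0}B$.

A \emph{level} is a number $u\in\{0,1/J,\dots,1\}$, and $u^+:=u+1/J$. The \emph{caps} of level $u$ are the $N^u$ equal subintervals $\theta$ of $[-1,1]$. For a cap with centre $\xi_\theta$, let
\[
A_\theta(x,t):=\big(N^{-u}(x+t\phi'(\xi_\theta)),\,N^{-2u}t\big).
\]
The \emph{tubes} with cap $\theta$ are the $N^u\times N^{2u}$ parallelograms $T=A_\theta^{-1}(n+[0,1)^2)$, $n\in\Z^2$. We denote the cap of $T$ by $\theta(T)$, and the time coordinate of its centre by $t_T$.

Choose a real Schwartz function $\chi_1$ with $\|\chi_1\|_2=1$ and Fourier support in $(-\frac12,\frac12)$. Put $\chi_T:=(\chi_1\otimes\chi_1)(A_\theta(\cdot)-n)$. By Poisson summation, $\sum_{\theta(T)=\theta}\chi_T^2=1$. Let $\cH_T$ be the space of $L^2$ functions with Fourier support in
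\[
\{(\xi,\xi'):|\xi-\xi_\theta|\le C_0N^{-u},\ |\xi'-\phi(\xi_\theta)-\phi'(\xi_\theta)(\xi-\xi_\theta)|\le C_0N^{-2u}\},
\]
where $C_0=C_0(\phi)$ is large. For $g_T\in\cH_T$ put $c_T:=N^{-3u/2}\|g_T\|_2$. Bernstein's inequality gives $\|g_T\|_\infty\lesssim c_T$.

For tubes $T,T'$ of levels $u,u^+$, we write $T\prec T'$ if $\theta(T')\subset\theta(T)$ and $T$ meets the concentric dilate $R^{\epsilon_0}T'$. If $\theta(T')\subset\theta(T)$ but $T\not\prec T'$, then $\chi_T\chi_{T'}$ is $O(R^{-100})$ and decays rapidly in the distance between the tubes. Such terms are negligible everywhere below.

\begin{definition}[Systems]
A \emph{system} $\Sy=(\T_u)_u$ consists of a finite set $\T_u$ of tubes at each level. A \emph{chain} is a sequence $T\prec\dots\prec T'$ of tubes of the system. We then say that $T$ lies \emph{below} $T'$, and $T'$ \emph{above} $T$. A \emph{path} is a chain from level $0$ to level $1$.

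Let $\cH_u:=\bigoplus_{T\in\T_u}\cH_T$, with norm $\|g\|^2=\sum_Tc_T^2$. Define $U_u:\cH_{u^+}\to\cH_u$ by
\[
(U_ug)_T:=\chi_T\sum_{T'\in\T_{u^+},\ T\prec T'}\chi_{T'}g_{T'},
\]
and let $U_{u,v}:\cH_v\to\cH_u$ be the composition of these maps. For an interval $I$, let $\one_I$ be the projection to the tubes with $t_T\in I$.
\end{definition}

If $T$ lies below $T'$, then $T\subset CR^{\epsilon_0}T'$. Hence there are $\les1$ chains that start at a given tube and end at a tube with a given cap.

We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}, for wave packets of bounded height.

\begin{thm}\label{thm-dec}
Let $\epsilon,\epsilon'>0$ and $\rho\ge1$. Let $\W$ be a set of $\rho^{1/2}\times\rho$ tubes from the wave packet tiling associated with a smooth curve of curvature $\sim1$. For $T\in\W$, let $F_T$ be bounded by $1$ and rapidly decaying away from $T$, with Fourier support in the corresponding $O(\rho^{-1/2})\times O(\rho^{-1})$ box along the curve. If $Y$ is a union of $\rho^{1/2}$-squares, each meeting at most $M\ge1$ of the dilates $\rho^{\epsilon'}T$, then
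\[
\Big\|\sum_{T\in\W}F_T\Big\|_{L^6(Y)}^6\lesssim_{\epsilon,\epsilon'}\rho^\epsilon M^2\rho^{3/2}|\W| .
\]
\end{thm}

All the Fourier analysis in our proof is contained in the next lemma. Part (ii) is a form of an inequality of Carbery, Iliopoulou and Wang \cite{CIW}.

\begin{lemma}\label{lem-step}
Suppose that each tube of $\T_u$ lies below at most $A$ tubes of $\T_{u^+}$, and each tube of $\T_{u^+}$ lies above at most $B$ tubes of $\T_u$. Then
\begin{itemize}
\item[(i)] $\|U_u\|^2\lesssim AB$;
\item[(ii)] $\|U_u\|^2\les KB^{2/3}$;
\item[(iii)] $\|\one_IU_u\|^2\les K$ for every interval $I$ with $|I|\les N^{2u}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may work with one cap $\theta$ of level $u$ at a time. Let $c_{T'}$ and $c_T$ denote the sizes of the components of $g$ and of $U_ug$. Bernstein's inequality gives $c_T\lesssim\sum_{T\prec T'}c_{T'}$, so (i) is Schur's test. For the other parts, let $F=\sum_{T'}\chi_{T'}g_{T'}$, where $T'$ runs over the tubes of $\T_{u^+}$ with $\theta(T')\subset\theta$. Then $(U_ug)_T=\chi_TF$ up to a negligible error.

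For (ii), a dyadic decomposition lets us assume that $c_{T'}\sim1$ on a set $\W$ and $c_{T'}=0$ elsewhere. Let $Y_M$ consist of the tubes $T\in\T_u$ that lie below $\sim M$ members of $\W$. Double counting gives $M|Y_M|\lesssim B|\W|$. By H\"older's inequality, $c_T^6\lesssim N^{-3u}\int|\chi_T|^3|F|^6$. In the coordinates $A_\theta$, the tubes $T$ are unit squares and $F$ is a sum of wave packets at scale $\rho=K^2$. Theorem \ref{thm-dec} therefore gives $\sum_{T\in Y_M}c_T^6\les M^2K^3|\W|$. Consequently
\[
\sum_{T\in Y_M}c_T^2\les\Big(\frac{B|\W|}M\Big)^{2/3}(M^2K^3|\W|)^{1/3}=KB^{2/3}|\W|,
\]
and we sum over dyadic $M$.

For (iii), write $F=\sum_{\theta'}F_{\theta'}$ according to the caps of level $u^+$. Plancherel's theorem in $x$ and Bernstein's inequality in $t$ give, for every $t$,
\[
\|F(\cdot,t)\|_2^2\lesssim\sum_{\theta'}\|F_{\theta'}(\cdot,t)\|_2^2\lesssim N^{-2u^+}\sum_{\theta'}\|F_{\theta'}\|_2^2\le N^{-2u^+}\sum_{T'}\|g_{T'}\|_2^2=N^{u^+}\|g\|^2 .
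\]
The sum $\sum_{t_T\in I}\chi_T^2$ is bounded by a function of $t$ with integral $\les N^{2u}$. Hence
\[
\sum_{t_T\in I}c_T^2\les N^{-3u}N^{2u}N^{u^+}\|g\|^2=K\|g\|^2.\qedhere
\]
\end{proof}

\section{The weighted extension estimate}\label{sec3}

In this section we prove Theorem \ref{thm-weighted} in the following form.

\begin{thm}\label{thm-reduction}
Under the hypotheses of Theorem \ref{thm-weighted},
\[
\int|Ef|^2\,d\nu\lesssim_\epsilon R^{\lambda+\epsilon}\|\nu\|^\tau\|f\|_q^2 .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-weighted} using Theorem \ref{thm-reduction}]
Let $\|f\|_q=1$, so that $|Ef|\lesssim1$. Apply Theorem \ref{thm-reduction} to the restriction of $\nu$ to $X_A=\{|Ef|\sim A\}$. Since $1-\tau=2/q$, we get $A^q\nu(X_A)\lesssim R^{(\lambda+\epsilon)q/2}$. Now sum over dyadic $A\ge R^{-1}$. The smaller values contribute $O(1)$.
\end{proof}

\subsection{Uniform systems and branching functions}
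We argue by contradiction. Suppose that for some $\epsilon>0$ and arbitrarily large $R$ there are $f$ and $\nu$ with
\[
\|f\|_q=1,\qquad\int|Ef|^2\,d\nu\ge R^{\lambda+\epsilon}\|\nu\|^\tau .
\]
As $|Ef|\lesssim1$, we have $\|\nu\|\ge1$. For each $J$, we choose first $\epsilon_0$ and then such an $R$, so that all factors hidden in $\les$ are at most $R^{1/J}$. Enlarging $R$ by a factor $O_J(1)$, we may assume $R=K^{2J}$. We will let $J\to\infty$ along a subsequence, and $o(1)$ refers to this limit. Logarithms are to base $N$.

Let $\Psi$ be a Schwartz function with $|\Psi|\ge1$ on $B_1$ and Fourier support in $B_1$. Put $F_\theta=\Psi(\cdot/R)E(f\one_\theta)$ and $F=F_{[-1,1]}$. For tubes $T$ of level $1$, let $g_T=\chi_TF_{\theta(T)}$. If all tubes are kept, then $(U_{0,1}g)_T=\chi_TF$ up to a negligible error. Since $F=\sum\chi_T^2F$, with the sum over the tubes of level $0$, we have
\[
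\int|Ef|^2\,d\nu\lesssim\sum_T\varpi(T)\|\chi_TF\|_2^2,\qquad\varpi(T):=\int|\chi_T|\,d\nu .
\]
The tubes with $\varpi(T)<R^{-10}$ contribute $O(1)$. By pigeonholing, we find a system $\Sy$ and a number $\omega$ such that $\varpi(T)\sim N^\omega$ on $\T_0$ and
\begin{equation}\label{eq-large}
N^\omega\|U_{0,1}g\|^2\ges R^{\lambda+\epsilon}\|\nu\|^\tau .
\end{equation}
Here and below $g$ is restricted to the tubes that lie on a path of the system in use. We may assume that $\Sy$ has $\les R^3$ paths.

\begin{definition}[Cells]
Let $u$ be a level and $a\in J^{-1}\Z\cap[2u,2]$. An \emph{$(a,u)$-cell} consists of the tubes with a given cap of level $u$ whose indices $n$ lie in a given dyadic square of side $N^{a-2u}$.
\end{definition}

An $(a,u)$-cell fills a parallelogram of size $N^{a-u}\times N^a$, and a $(2u,u)$-cell is a single tube. A path passes through one cell of each type. If $a'\le a$ and $u'\ge u$, its $(a',u')$-cell determines its $(a,u)$-cell up to $\les1$ choices.

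We now pass to three successive subsystems $\Sy\supset\Sy_0\supset\Sy_1\supset\Sy_2$. Let $P(\cdot)$ denote the number of paths, and let $\Sy_0$ maximise $\|U_{0,1}g\|/P^{\epsilon_0}$ among the subsystems with $P\geq1$. Then \eqref{eq-large} holds for $\Sy_0$.

The vector $U_{0,1}g$ is a sum over paths. So if the tubes of each level are split into $(\log R)^{O_J(1)}$ classes, we can keep one class at each level and lose only a factor $(\log R)^{O_J(1)}$ in $\|U_{0,1}g\|$. By the maximality of $\Sy_0$, the resulting system still has $\ges P(\Sy_0)$ paths. We use this twice.

First we choose $\Sy_1$ so that the following quantities, \emph{computed in $\Sy_0$}, are constant up to a factor $2$ over the tubes $T$ of each level $u$ of $\Sy_1$:
\begin{itemize}
\item the number of chains from $T$ up to level $1$, written $N^{m(1)-m(u)}$ with $m(0)=0$;
\item the number of chains from level $0$ up to $T$, written $N^{\eta(u)}$;
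\item for each $a$, the number of paths through the $(a,u)$-cell of $T$, which we write as $N^{b(a,u)+m(1)-m(u)}$.
\end{itemize}
We may take $b(2u,u)=\eta(u)$. We also write $P(\Sy_0)=N^{H+m(1)}$. Thus $m$ is the branching function of the directions through a point, and $N^{b(a,u)}$ is roughly the number of points that feed into an $(a,u)$-cell.

Next, let $\beta<v$ be levels and $s\in J^{-1}\Z\cap[0,1]$. For a tube $T$ of level $v$, consider the times $t_{T'}$ of the tubes $T'$ of level $\beta$ below $T$ \emph{in $\Sy_1$}. The \emph{$s$-content} of $T$ is the minimum of $\sum_I(|I|/N^{2v})^s$ over all covers of these times by dyadic intervals of lengths $N^{2v-y}$, where $y\in2J^{-1}\Z\cap[0,v-\beta]$. We choose $\Sy_2$ so that, for all $s,\beta,v$, this content is $\sim N^{-c(s,\beta,v)}$ for every tube of level $v$ in $\Sy_2$. Note that $c(s,\beta,v)\ge-o(1)$.

From now on, the operators $U_{u,v}$ are those of $\Sy_2$. They satisfy \eqref{eq-large}. We equip the paths of $\Sy_2$ with the uniform probability, and put
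\[
h(a,u):=H+m(u)-b(a,u).
\]

\begin{lemma}\label{lem-uniform}
The following properties hold.
\begin{itemize}
\item[(U1)] Let $u<v$. In $\Sy_1$, there are $\lesssim N^{m(v)-m(u)}$ tubes of level $v$ above a tube of level $u$, and $\lesssim N^{\eta(v)-\eta(u)}$ tubes of level $u$ below a tube of level $v$. For $a'\leq a$, an $(a,u)$-cell contains $\lesssim N^{b(a,u)-b(a',u)}$ of the $(a',u)$-cells that meet $\Sy_1$.
\item[(U2)] There are $\lesssim N^{h(a,u)}$ cells of type $(a,u)$ that meet $\Sy_1$, and each of them has probability $\les N^{-h(a,u)}$.
\item[(U3)] $\omega+b(a,u)\le\alpha a-(\alpha-1)_+u+o(1)$ and $\omega+H\le\log\|\nu\|+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Distinct tubes above $T$ give disjoint families of chains from $T$ to level $1$ in $\Sy_0$. This proves the first bound in (U1). The other two, and the count in (U2), follow in the same way. The probability bound holds because $P(\Sy_2)\ges P(\Sy_0)$.

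By the count in (U2), some $(a,u)$-cell carries $\ges N^{b(a,u)+m(1)-m(u)}$ paths of $\Sy_2$. They start in a $\les1$ dilate of the cell, and each starting tube accounts for $\les N^{m(1)-m(u)}$ of them. So this dilate contains $\ges N^{b(a,u)}$ tubes of $\T_0$. It can be covered by $\les 1$ discs of radius $N^a$, and also by $\les N^u$ discs of radius $N^{a-u}$. The hypothesis on $\nu$ now gives the first bound in (U3). For the second, note that $\Sy_2$ has $\ges N^H$ tubes of level $0$.
\end{proof}

By (U2), with probability $1-o(1)$ the $(a,u)$-cell of a random path has probability $N^{-h(a,u)+o(1)}$. Hence $h$ is Lipschitz up to errors $o(1)$. The case $a=2u$ also shows that a typical tube retains in $\Sy_2$ a proportion $N^{-o(1)}$ of its upward chains. Therefore $-o(1)\le m(v)-m(u)\le v-u+o(1)$ for $u<v$.

Passing to a subsequence, we may assume that $\omega$ and $H$ converge, and that $m$ and $b$ converge uniformly to Lipschitz functions. We use the same letters for the limits. The function $m$ is non-decreasing and $1$-Lipschitz. Whenever real parameters are used to specify levels or cells, they are to be replaced by nearby grid values.

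The next lemma turns branching functions into configurations of squares and lines. Given $a$ and $u$, write
\begin{equation}\label{eq-increments}
\begin{gathered}
d(y):=b(a,u)-b(a-y,u),\qquad\zeta(y):=b(a,u)-b(a,u+y),\\ n(y):=m(u+y)-m(u).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-cell}
Let $y>0$, $2(u+y)\le a\le2$ and $\delta=N^{-y}$. There is an $(a,u)$-cell $C$ which, after being mapped affinely to the unit square, yields a set $\cP$ of $\delta$-squares, a set $\cL$ of lines, and families $\cL(p)\subset\cL$ passing within $N^{o(1)}\delta$ of each $p\in\cP$. Up to factors $N^{o(1)}$, they satisfy the following for $0\le y'\le y$:
\begin{itemize}
\item[(i)] $|\cP|=N^{d(y)}$, and an $N^{-y'}$-ball contains at most $N^{-d(y')}|\cP|$ of its squares;
\item[(ii)] $|\cL|=N^{\zeta(y)+n(y)}$, and an $N^{-y'}$-ball contains at most $N^{-\zeta(y')-n(y')}|\cL|$ of its lines;
\item[(iii)] $|\cL(p)|=N^{n(y)}$, and an $N^{-y'}$-ball contains at most $N^{-n(y')}|\cL(p)|$ of its lines.
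\end{itemize}
The squares are $(a-y,u)$-cells. The lines are the axes of the $(a,u+y)$-cells of some paths of $\Sy_2$ through $C$.
\end{lemma}

\begin{proof}
Let $C$, $C'$ and $T$ be the $(a,u)$-cell, the $(a,u+y)$-cell and the tube of level $u$ of a random path. By (U2), the pair $(C,C')$ takes $\les N^{h(a,u+y)}$ values. So with probability $1-o(1)$, the values taken by $C$, by $(C,C')$ and by $T$ have probabilities
\[
\ges N^{-h(a,u)},\qquad\ges N^{-h(a,u+y)},\qquad\ges N^{-h(2u,u)}
\]
respectively. Fix a value of $C$ given which this event has probability at least $3/4$.

Let $\cL$ consist of the cells $C'$ for which $(C,C')$ obeys the lower bound above. Call a tube $T\in C$ \emph{good} if the event has probability at least $1/2$ given $T$. Given $C$, the tube $T$ is good with probability at least $1/2$. Let $\cP$ consist of the $(a-y,u)$-cells that contain a good tube. Fix one good tube in each $p\in\cP$, and let $\cL(p)$ consist of the members of $\cL$ that lie on paths through it.

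The upper bounds in (i) and (iii) follow from (U1). The upper bounds in (ii), and the lower bounds on $|\cP|$ and $|\cL|$, follow by comparing the three lower bounds with the upper bounds in (U2). Finally, $\les N^{\eta(u)+m(1)-m(u+y)}$ paths pass through a good tube $T$ and use a given cap of level $u+y$, whereas $\ges N^{\eta(u)+m(1)-m(u)}$ paths pass through $T$. Hence $|\cL(p)|\ges N^{n(y)}$.
\end{proof}

\subsection{Two scale selection lemmas}
Our first cut is the following. Fix
\begin{equation}\label{eq-beta}
\beta\in[0,1]\quad\text{minimising}\quad m(u)-m_0u .
\end{equation}
The directions then satisfy a Katz--Tao condition before $\beta$ and a Frostman condition after it:
\begin{equation}\label{eq-cut}
m(\beta)-m(u)\le m_0(\beta-u)\ \ (u\le\beta),\qquad m(u)-m(\beta)\ge m_0(u-\beta)\ \ (u\ge\beta).
\end{equation}

\begin{lemma}\label{lem-sparse}
For every $a\in[2\beta,2]$,
\[
\omega+b(a,\beta)\le\alpha a-(\alpha-1)_+\beta-(q-1)m(\beta).
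\]
\end{lemma}

\begin{proof}
Let $u$ be the largest point of $[0,\beta]$ with $m(u)=0$, and put $y=\beta-u$. If $y=0$, the claim is (U3). Otherwise take $\cP$ and $\cL$ from Lemma \ref{lem-cell}. By part (i) and (U3), $\cP$ is a $(\delta,\alpha,C_1N^{o(1)})$-KT set, where
\[
\log C_1=\alpha(a-y)-(\alpha-1)_+u-\omega-b(a-y,u)\ge0 .
\]
We have $m_0\le\min\{\alpha,2-\alpha\}$. So by part (iii) and \eqref{eq-cut}, each $\cL(p)$ satisfies the first hypothesis of Theorem \ref{thm-twoends} with $t=\alpha$ and $C_2=N^{o(1)}$. For every $\epsilon_1>0$ we have $m(u+\epsilon_1y)>0$, so the second hypothesis holds for some $\epsilon_2>0$.

We apply Theorem \ref{thm-twoends} with $M=N^{m(\beta)-o(1)}$, let $J\to\infty$, and then let its parameters $\epsilon,\epsilon_1$ tend to $0$. This gives
\[
b(a,u)-b(a,\beta)+m(\beta)\ge-\log C_1-\frac{\alpha y}2+\frac32m(\beta)+b(a,u)-b(a-y,u),
\]
that is,
\[
\omega+b(a,\beta)\le\alpha a-(\alpha-1)_+u-\frac{\alpha y+m(\beta)}2 .
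\]
It remains to check that $(q-\frac32)m(\beta)\le(\frac\alpha2-(\alpha-1)_+)y$. This holds because $m(\beta)\le m_0y$ by \eqref{eq-cut}, while $(q-\frac32)m_0=\frac\alpha2-(\alpha-1)_+$ by \eqref{eq-exponents}.
\end{proof}

For $v\in(\beta,1]$ and $s\in(0,1]$, we say that level $v$ is \emph{$s$-rich} if $c(s,\beta,v)\to0$.

\begin{lemma}\label{lem-rich}
Suppose that level $v$ is $s$-rich. Let $\beta\le u<u+L\le v$, and use the notation \eqref{eq-increments} with $a=2v$. If $n(y)\ge m'y$ on $[0,L]$ for some $m'\in(0,1]$, then for $0\le y\le L$,
\[
\zeta(y)\ge y\min\{1,s+m'\},\qquad d(y)\ge y\big(s+\min\{1,s+m'\}\big).
\]
\end{lemma}

\begin{proof}
Let $d_*$ and $\zeta_*$ be the infima of $d(y)/y$ and $\zeta(y)/y$ over $(0,L]$. Both are non-negative. Fix $y\in(0,L]$ and apply Lemma \ref{lem-cell}.

The family $\cL$ is a $(\delta,\zeta_*+m',N^{o(1)})$-set. For $\ell\in\cL$, choose a path that defines it, and let $T$ be the tube of level $v$ on this path. Consider the $(a-y,u)$-cells of the tubes of level $u$ below $T$ in $\Sy_1$. After rescaling, they are $\delta$-squares within $N^{o(1)}\delta$ of $\ell$. By richness and the discrete Frostman lemma \cite[Proposition A.1]{FO}, they contain a $(\delta,s,N^{o(1)})$-set of cardinality at least $\delta^{-s}N^{-o(1)}$. As $\ell$ varies, all these squares lie in $\les1$ cells of type $(a,u)$ near $C$. By (U1), there are at most $N^{d(y)+o(1)}$ of them. Theorem \ref{thm-RW} gives $d(y)\ge y(s+G(s,\zeta_*+m'))$, and so
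\begin{equation}\label{eq-primal}
d_*\ge s+G(s,\zeta_*+m').
\end{equation}

On the other hand, $\cP$ is a $(\delta,d_*,N^{o(1)})$-set, and each $\cL(p)$ is a $(\delta,m',N^{o(1)})$-set of cardinality $N^{n(y)+o(1)}$. The dual form of Theorem \ref{thm-RW} gives $\zeta(y)\ge yG(m',d_*)$, and so
\begin{equation}\label{eq-dual}
\zeta_*\ge G(m',d_*).
\end{equation}

Suppose that $\zeta_*<\min\{1,s+m'\}$. Then each of the three terms in $G(s,\zeta_*+m')$ exceeds $\zeta_*$, and \eqref{eq-primal} gives $d_*>s+\zeta_*$. But then each of the three terms in $G(m',d_*)$ exceeds $\zeta_*$, contrary to \eqref{eq-dual}. Hence $\zeta_*\ge\min\{1,s+m'\}$. Substituting this in \eqref{eq-primal} gives the bound for $d_*$.
\end{proof}

We can now make the second cut.

\begin{lemma}\label{lem-dense}
Suppose that level $v$ is $\kappa$-rich, and let $w\in[\beta,v]$ minimise $m(u)-(1-\kappa)u$. Then
\[
b(2v,\beta)-\eta(v)\ge m(w)-m(\beta)+\kappa(w-\beta)+(v-w).
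\]
\end{lemma}

\begin{proof}
Let $\check m$ be the greatest convex minorant of $m$ on $[\beta,v]$. By \eqref{eq-cut}, its slopes lie in $[m_0,1]$. Put $Z(u)=-b(2v,u)$.

If $m(u)=\check m(u)$ and $\check m$ has right derivative $m'$ at $u<v$, then $m(u+y)-m(u)\ge m'y$ for all $y\in[0,v-u]$. So Lemma \ref{lem-rich} gives
\[
Z(u+y)-Z(u)\ge y\min\{1,\kappa+m'\}.
\]
We use this in two ways. At almost every point of the contact set $\{m=\check m\}$, it bounds $Z'$ from below. On each complementary interval, where $\check m$ is linear, it bounds the increment of $Z$. Since $Z$ is Lipschitz,
\[
Z(v)-Z(\beta)\ge\int_\beta^v\min\{1,\kappa+\check m'(u)\}\,du .
\]
Finally, $\check m(w)=m(w)$, and $\check m'$ is at most $1-\kappa$ before $w$ and at least $1-\kappa$ after $w$. The integral is therefore the claimed right-hand side.
\end{proof}

\subsection{Proof of Theorem \ref{thm-reduction}}
For levels $v\ge\beta$, define
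\[
\Phi(v):=\log\|U_{\beta,v}\|^2-(v-\beta).
\]
The weight, as seen from level $\beta$, is described by
\[
X(v):=b(2v,\beta)-\eta(\beta),\qquad\gamma:=\max_{2\beta\le a\le2}\big[b(a,\beta)-\eta(\beta)-\alpha(a-2\beta)\big]\ge0 .
\]
Thus
\begin{equation}\label{eq-X}
0\le X(v)\le\gamma+2\alpha(v-\beta).
\end{equation}
Fix a small $\epsilon'>0$ and put
\[
B(v):=\tau X(v)+(1-\tau)\gamma+2(\lambda+\epsilon')(v-\beta).
\]

\begin{claim}\label{claim}
We have $\Phi(v)\le B(v)+o(1)$, uniformly over the levels $v\ge\beta$.
\end{claim}

Steps 1--3 prove the claim, and Step 4 uses it to contradict \eqref{eq-large}.

\subsection*{Step 1: three inequalities for $\Phi$}
Let $\beta\le w\le v$. We multiply the bounds of Lemma \ref{lem-step}(i) and (ii) over consecutive levels, using (U1). This gives
\begin{align}
\Phi(w)&\le m(w)-m(\beta)+\eta(w)-\eta(\beta)-(w-\beta)+o(1),\label{eq-schur}\\
\Phi(v)&\le\Phi(w)+\tfrac23(\eta(v)-\eta(w))+o(1).\label{eq-dec}
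\end{align}
The third inequality is a many-scale version of the usual two-ends reduction:
\begin{equation}\label{eq-local}
\Phi(v)\le\max_{0\le y\le v-\beta}\big[\Phi(v-y/2)+sy\big]-c(s,\beta,v)+o(1),
\end{equation}
where $y$ runs over $2J^{-1}\Z$.

To prove it, choose for each $T\in\T_v$ a cover by disjoint intervals that realises its $s$-content. For $g\in\cH_v$ and an interval $I$, let $g^I$ be the restriction of $g$ to the tubes whose cover uses $I$. Then
\[
U_{\beta,v}g=\sum_I\one_IU_{\beta,v}g^I .
\]
Suppose $|I|=N^{2v-y}$, and put $v'=v-y/2$. The tubes of a level $u\ge v'$ that lie above the range of $\one_I$ have their times in an interval of length $\les N^{2u}$. So Lemma \ref{lem-step}(iii) applies at every level between $v'$ and $v$, and
\[
\|\one_IU_{\beta,v}g^I\|^2\les\|U_{\beta,v'}\|^2N^{v-v'}\|g^I\|^2 .
\]
For fixed $y$, the projections $\one_I$ are mutually orthogonal, and each cover uses $\lesssim N^{sy-c(s,\beta,v)}$ intervals of this length. Summing over $I$, and then over the $O(J)$ values of $y$, proves \eqref{eq-local}.

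\subsection*{Step 2: an extremal level is $\kappa$-rich}
Suppose that Claim \ref{claim} fails. For each $J$, let $v$ maximise $\Phi-B$. Along a subsequence, $v$ converges and the maximum tends to some $\Delta>0$. By \eqref{eq-schur} and $B\ge0$, the number $\Delta$ is finite and the limit satisfies $v>\beta$.

Let $d$ be as in \eqref{eq-increments} with $u=\beta$ and $a=2v$, so that $d(y)=X(v)-X(v-y/2)$. Put
\[
d_*:=\inf_{0<y\le v-\beta}\frac{d(y)}y,\qquad s:=\min\{\kappa,\ \tau d_*+\lambda+\epsilon'\}>0 .
\]
For $0\le y\le v-\beta$ we then have
\[
B(v)-B(v-y/2)=\tau d(y)+(\lambda+\epsilon')y\ge sy .
\]
Insert $\Phi\le B+\Delta+o(1)$ on the right of \eqref{eq-local}. We get
\[
\Phi(v)\le B(v)+\Delta-c(s,\beta,v)+o(1).
\]
By the choice of $v$, this forces $c(s,\beta,v)\to0$. So level $v$ is $s$-rich.

By \eqref{eq-cut}, Lemma \ref{lem-rich} applies with $u=\beta$ and $m'=m_0$. Since $s+m_0\le\kappa+m_0\le1$, it gives $d_*\ge2s+m_0$. If $s<\kappa$, then, using $m_0=\alpha-2\kappa$,
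\[
s>\tau(2s+m_0)+\lambda=2\tau s+(1-2\tau)\kappa .
\]
As $\tau<1/2$, this says that $s>\kappa$, which is absurd. Hence $s=\kappa$.

\subsection*{Step 3: applying Lemma \ref{lem-dense}}
Let $w$ be given by Lemma \ref{lem-dense}. In \eqref{eq-dec}, we estimate two thirds of $\Phi(w)$ by \eqref{eq-schur}. The terms $\eta(w)$ cancel, and we obtain
\[
\Phi(v)\le\tfrac13\Phi(w)+\tfrac23\big[m(w)-m(\beta)-(w-\beta)+\eta(v)-\eta(\beta)\big]+o(1).
\]
By Lemma \ref{lem-dense}, the bracket is at most $X(v)-(v-\beta)-\kappa(w-\beta)$. For the remaining third, \eqref{eq-X} and $\lambda+\tau\alpha=\kappa$ give
\[
\Phi(w)\le B(w)+\Delta+o(1)\le\gamma+2(\kappa+\epsilon')(w-\beta)+\Delta+o(1).
\]
Now the terms $\kappa(w-\beta)$ cancel as well, and
\[
\Phi(v)\le\tfrac13\gamma+\tfrac23\big(X(v)-(v-\beta)\big)+\tfrac23\epsilon'(v-\beta)+\tfrac13\Delta+o(1).
\]
By \eqref{eq-X}, $\frac23X(v)\le\tau X(v)+(\frac23-\tau)(\gamma+2\alpha(v-\beta))$. Since $\frac{4\alpha-2}3-2\tau\alpha=2\lambda$, we conclude that
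\[
\Phi(v)\le B(v)+\Delta/3+o(1).
\]
This contradicts the choice of $v$, and proves Claim \ref{claim}.

\subsection*{Step 4: estimating $\|U_{0,1}g\|$}
Let $g$ again denote the vector in \eqref{eq-large}. For each cap $\theta$ of level $1$,
\[
\sum_{\theta(T)=\theta}\|g_T\|_2^2\le\|F_\theta\|_2^2\lesssim R\|f\one_\theta\|_2^2 .
\]
By (U2), the paths of $\Sy_2$ use $\lesssim N^{h(2,\beta)}$ caps of level $\beta$. Their union has length $\lesssim N^{h(2,\beta)-\beta}$. H\"older's inequality, with $\|f\|_q=1$ and $1-2/q=\tau$, therefore gives
\begin{equation}\label{eq-holder}
\log\|g\|^2\le-1+\tau\big(H+m(\beta)-b(2,\beta)-\beta\big)+o(1).
\end{equation}
By Lemma \ref{lem-step}(i) and Claim \ref{claim},
\[
\log\|U_{0,\beta}\|^2\le m(\beta)+\eta(\beta)+o(1),\qquad\log\|U_{\beta,1}\|^2\le B(1)+1-\beta+o(1).
\]
We add these three bounds and use $X(1)=b(2,\beta)-\eta(\beta)$. The result is
\begin{align*}
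\log\big(N^\omega\|U_{0,1}g\|^2\big)\le{}&\tau(\omega+H)+(1+\tau)(m(\beta)-\beta)\\
&+(1-\tau)(\omega+\eta(\beta)+\gamma)+2(\lambda+\epsilon')(1-\beta)+o(1).
\end{align*}
Lemma \ref{lem-sparse} says exactly that
\begin{equation}\label{eq-gamma}
\omega+\eta(\beta)+\gamma\le2\alpha\beta-(\alpha-1)_+\beta-(q-1)m(\beta).
\end{equation}
After we substitute this, the coefficient of $m(\beta)$ is $1+\tau-(1-\tau)(q-1)=0$. Leaving aside $\epsilon'$, the coefficient of $\beta$ is
\[
-(1+\tau)+(1-\tau)(2\alpha-(\alpha-1)_+)-2\lambda=\kappa-\tau-(1-\tau)(\alpha-1)_+=0 .
\]
Using (U3) and $R=N^2$, we arrive at
\[
N^\omega\|U_{0,1}g\|^2\le R^{\lambda+\epsilon'+o(1)}\|\nu\|^\tau .
\]
For $\epsilon'<\epsilon$ this contradicts \eqref{eq-large}. Theorem \ref{thm-reduction} is proved. \qed

\begin{remark}\label{rem-L2}
The same proof recovers the known $L^2$ estimate for every $\phi$. Normalise $\|f\|_2=1$ and replace \eqref{eq-holder} by $\log\|g\|^2\le-1+o(1)$. Since $B(1)\le\gamma+2(\kappa+\epsilon')(1-\beta)$, the bound \eqref{eq-gamma} gives
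\[
\log\big(N^\omega\|U_{0,1}g\|^2\big)\le2\kappa+(\kappa-(\alpha-1)_+)\beta+2\epsilon'+o(1).
\]
The right-hand side is largest at $\beta=1$. Hence $\int|Ef|^2\,d\nu\lesssim_\epsilon R^{\min\{\alpha-1/2,\,\alpha/2\}+\epsilon}\|f\|_2^2$.
\end{remark}

\section{Decay of \texorpdfstring{$L^p$}{Lp}-means}\label{sec4}

By cutting $\Sigma$ into arcs and making affine changes of variables, we may assume that $\Sigma$ is the graph of $\phi$ over $[-1,1]$. The estimate that defines $\sigma_p(\alpha,\Sigma)$ is then equivalent to
\begin{equation}\label{eq-dualform}
\int|Ef(Rz)|\,d\mu(z)\lesssim R^{-\sigma}\|f\|_{p'}\qquad\text{for all $\alpha$-Frostman $\mu$}.
\end{equation}
Indeed, \eqref{eq-dualform} implies that estimate by duality. For the converse, write $|Ef(R\,\cdot)|=\varrho\,Ef(R\,\cdot)$ with $|\varrho|=1$, and split $\varrho\mu$ into four positive measures, each at most $\mu$. The form \eqref{eq-dualform} also shows that the exponent is invariant under affine maps of $\Sigma$.

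\subsection{Proof of the lower bound}
Let $\mu$ be $\alpha$-Frostman, and let $\nu$ be $R^\alpha$ times the image of $\mu$ under $z\mapsto Rz$. By H\"older's inequality and Theorem \ref{thm-weighted},
\[
\int|Ef(Rz)|\,d\mu(z)\le\|\mu\|^{1-1/q}R^{-\alpha/q}\|Ef\|_{L^q(\nu)}\lesssim_\epsilon R^{\lambda/2-\alpha/q+\epsilon}\|f\|_q .
\]
By \eqref{eq-exponents},
\[
\frac\alpha q-\frac\lambda2=\frac{\alpha-\kappa}2=\frac{\alpha+1}6 .
\]
Thus $\sigma_p\ge(\alpha+1)/6$ for $p=p_\alpha$, and hence for all $p\le p_\alpha$.

Next, $\sigma_2\ge\max\{1/4,\alpha/4\}=k_2(\alpha)$ by \cite{Mat,Wolff,Erd}, or by Remark \ref{rem-L2}. The quantity $k_p(\alpha)$ is an increasing affine function of $1/p$, and it equals $(\alpha+1)/6$ at $p=p_\alpha$. So H\"older's inequality gives $\sigma_p\ge k_p(\alpha)$ for $p_\alpha\le p\le2$. This proves \eqref{eq-main}.

\subsection{Sharpness}\label{sub-examples}
It is enough to test \eqref{eq-dualform} on probability measures that are supported in a ball of bounded radius and satisfy $\mu(B(z,r))\lesssim r^\alpha$.

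\begin{proof}[Proof of Example \ref{ex-knapp} and Theorem \ref{thm-main}(i)]
We may assume $\phi''>0$. Let $n=1$ if $\alpha\le1$, and $n=\lfloor R^{(\alpha-1)/2}\rfloor$ if $\alpha>1$. For $1\le j\le n$, put $\xi_j=jR^{-1/2}$ and $x_j=-jR/n$. Let $f_j(\xi)=e(-x_j\xi)$ for $|\xi-\xi_j|\le cR^{-1/2}$, with $c$ small, and $f_j=0$ elsewhere. Then $|Ef_j|\gtrsim R^{-1/2}$ on
\[
T_j=\{(x,t):0\le t\le R,\ |x-x_j+t\phi'(\xi_j)|\le R^{1/2}\}.
\]
At every time, the axes of these tubes are $R/n$-separated.

Let $\mu$ be normalised area on $R^{-1}\bigcup_jT_j$. In the three ranges $r\le R^{-1/2}$, $R^{-1/2}\le r\le1/n$ and $r\ge1/n$, the mass of an $r$-ball is $\lesssim r^2R^{1/2}/n$, $\lesssim r/n$ and $\lesssim r^2$ respectively. Each of these is $\lesssim r^\alpha$ for $r\le1$.

By averaging over signs, we find $f=\sum_j\pm f_j$ with $\int|Ef(Rz)|\,d\mu\gtrsim R^{-1/2}$. Since $\|f\|_{p'}\lesssim(nR^{-1/2})^{1/p'}$, \eqref{eq-dualform} forces $\sigma\le k_p(\alpha)$. For $p\ge p_\alpha$ this matches \eqref{eq-main}.
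\end{proof}

The second example is a variant of a solution of the Schr\"odinger equation studied by Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV}. We insert a quadratic phase, which makes $f$ bounded and preserves the constructive interference.

\begin{proof}[Proof of Theorem \ref{thm-main}(ii)]
Take $\phi(\xi)=\xi^2$. In view of Example \ref{ex-knapp}, it remains to show that $\sigma_1\le(\alpha+1)/6$. Put $n=\lfloor R^{(2-\alpha)/3}\rfloor$ and $\Lambda=R/(4n)$. Let $\psi$ be a smooth bump on $[-1,1]$ that equals $1$ on $[-\frac12,\frac12]$, and set
\[
f(\xi)=n^{-1/2}\psi(\xi)\sum_{j=1}^ne\Big(\frac{j^2}n-j\Lambda\xi\Big).
\]
Van der Corput's second derivative test gives $\|f\|_\infty\lesssim1$. By stationary phase, on the unit neighbourhood of $Q=[0,R/4]\times[R/2,R]$ we have
\[
|Ef(x,t)|=(2tn)^{-1/2}\Big|\sum_{j=1}^ne\Big(j^2\Big(\frac1n-\frac{\Lambda^2}{4t}\Big)+j\frac{\Lambda x}{2t}\Big)\Big|+O(n^{1/2}R^{-3/2}).
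\]

Let $Z$ be the set of $(x,t)\in Q$ for which both $\frac1n-\frac{\Lambda^2}{4t}$ and $\frac{\Lambda x}{2t}$ are integers. Since $\alpha>1/2$, we have $n^2=o(R)$. The times that occur in $Z$ are spaced $\sim n^2$ apart, and at each such time the points are spaced $\sim n$ apart. Hence $|Z|\sim R^2/n^3\sim R^\alpha$. For $1\le r\le R$, an $r$-ball contains
\[
\lesssim1+\frac rn+\frac{r^2}{n^3}\lesssim r^\alpha
\]
points of $Z$. Here we used that $r/n\le r^{1/2}$ when $r\le n^2$, and $r/n\le r^2/n^3$ otherwise.

Moving $(x,t)$ by a small constant $c$ changes each phase by $O(c)$, because $j\Lambda\le R/4$. Therefore
\[
|Ef|\gtrsim(n/R)^{1/2}\sim R^{-(\alpha+1)/6}
\]
on the $c$-neighbourhood of $Z$. Let $\mu$ be normalised area on this neighbourhood, rescaled by $R^{-1}$. Then $\mu(B(z,r))\lesssim r^\alpha$, and \eqref{eq-dualform} with $p=1$ forces $\sigma\le(\alpha+1)/6$.
\end{proof}

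\end{document}
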